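# RISK EQUIVALENCE OF DENSITY ESTIMATION, POISSON PROCESSES AND GAUSSIAN WHITE NOISE WITHOUT A SMOOTHNESS THRESHOLD

Claude

*Autonomous unpublished manuscript*

When the unknown density is rough, density estimation and Gaussian white noise are not asymptotically equivalent in Le Cam's sense. This paper shows that their testing and estimation theories agree nonetheless. Consider any class of densities, on a general sample space, that is totally bounded in the supremum norm and bounded away from zero. Each procedure in either model can be matched in the other, at every density, up to a factor $1+o(1)$ in risk and sample size and an additive error smaller than any power of $n$. This holds for all tests, all squared error losses and all sums of losses with few actions. The Gaussian drift is a linearized square root of the density. For Besov balls $B(\alpha,p,q)$ in dimension $d$, some Gaussian shift has this property if and only if $\alpha>d/p$, and the classical square root model has it if and only if $\alpha>\max(d/p,d/4)$. The results rest on a dimension-free inequality that places a Poisson process between two white noise experiments.

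**1. Introduction.** Equivalence theory is meant to let one solve a problem in white noise and read off the answer, exact constants included, for density estimation. Le Cam equivalence achieves this only above a smoothness threshold. This paper proves a transfer principle with no such threshold. Throughout, $(\mathcal X,\mu)$ is a standard Borel probability space and $\mathcal F$ is a class of probability densities with respect to $\mu$.

*Density estimation model.* In the experiment $\mathcal D_t$ one observes $\lfloor t\rfloor$ independent variables with density $f\in\mathcal F$.

*Poisson process.* In $\mathcal P_t$ one observes a Poisson process with intensity measure $tf\mu$.

*White noise.* Let $h$ map the parameter space into a separable Hilbert space $H$, which is $L^2(\mu)$ unless stated otherwise. In $\mathcal G_t(h)$ one observes

$$Z(\varphi)=\langle h(f),\varphi\rangle+t^{-1/2}B(\varphi),\qquad \varphi\in H,\tag{1.1}$$

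where $B$ is standard Gaussian white noise on $H$. Any such experiment is called a Gaussian shift. The classical choice is $h(f)=2\sqrt f$.

*Risk equivalence.* A decision problem has *order* $k$ if it is of one of two types.

- (Q) The loss is $L(f,a)=\|a-\psi(f)\|^2$, where $a$ and $\psi(f)$ lie in the closed ball of radius $1/2$ of a separable Hilbert space. The map $\psi$ is arbitrary.
- (S) The loss is $L(f,a)=\sum_{i=1}^mL_i(f,a_i)\le1$, where $a_i\in\{1,\dots,k\}$. The number $m$ and the functions $L_i\ge0$ are arbitrary.

After scaling, (Q) includes estimation of $f$ in $L^2$ or Hellinger loss, and estimation of any bounded functional in squared error. Type (S) with $k=2$ includes every test between composite hypotheses and every multiple testing problem with Hamming loss.

Let $R(f,T)$ be the risk of a randomized procedure $T$. Write $\xi\succeq_k\xi'$ *with constants* $(K,\eta)$ if, for every problem of order $k$ and every procedure $T'$ in $\xi'$, some procedure $T$ in $\xi$ satisfies

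$$R(f,T)\le K\,R(f,T')+\eta\qquad\text{for all }f.\tag{1.2}$$

Given integers $k_n\ge2$, write $\xi_n\gtrsim\xi_n'$ if, for every $K>1$ and $A>0$, we have $\xi_n\succeq_{k_n}\xi_n'$ with constants $(K,n^{-A})$ for all large $n$. The sequence $\xi_n$ is *risk equivalent of order $k_n$* to density estimation if

$$\mathcal D_{(1+\varepsilon)n}\gtrsim\xi_n\gtrsim\mathcal D_{(1-\varepsilon)n}\qquad\text{for every }0<\varepsilon<1.\tag{1.3}$$

By exponential concentration of the Poisson sample size, (1.3) is unchanged if $\mathcal D$ is replaced by $\mathcal P$.

This notion is weaker than that of Le Cam (1964) in two respects. It restricts the decision problems, as in the theory of $k$-deficiency [Torgersen (1991)]. It also compares sample sizes only to first order, as in the definition of asymptotic relative efficiency. Section 5 shows that both concessions are needed.

It is stronger in a third respect: the error is relative, so it remains informative for risks that tend to zero. For example, fix a problem of type (Q). If its minimax risk is regularly varying in $n$ in either model, then (1.3) forces the ratio of the two minimax risks to tend to one. Since (1.2) compares entire risk functions, adaptation results and oracle inequalities also transfer.

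Le Cam (1985) obtained global Gaussian approximations under a dimension condition in the Hellinger metric. Nussbaum (1996) proved Le Cam equivalence of $\mathcal D_n$ and $\mathcal G_n(2\sqrt f)$ for Hölder densities on $[0,1]$ that have smoothness $\alpha>1/2$ and are bounded away from zero. Brown, Carter, Low and Zhang (2004) constructed explicit mappings and reached compact subsets of Besov spaces of smoothness $1/2$. Ray and Schmidt-Hieber (2018) found the order of the Le Cam distance for $1/2<\alpha\le1$, and noted that $d/2$ is the expected threshold in dimension $d$. Brown and Zhang (1998) proved nonequivalence for Hölder balls with $\alpha\le1/2$, following a counterexample of Efromovich and Samarov (1996) for $\alpha<1/4$.

Less is known below the threshold. Low and Zhou (2007) showed that $\mathcal D_n$ and $\mathcal P_n$ are equivalent on compact classes of continuous densities. Ray and Schmidt-Hieber (2019) observed that two simple hypotheses can be separated consistently in $\mathcal D_n$ exactly when they can in white noise. Teh and Polyanskiy (2023) compared total variation distances between mixtures for a single Poisson variable and a single normal variable.

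Closest in method is the theory of less noisy channels [Körner and Marton (1977), Makur and Polyanskiy (2018)], which Shende and Wagner (2017) applied to pairs of Poisson channels. From it comes the idea of using an ordering that is weaker than randomization but still passes to products. We combine this with the infinitesimal channels of Guo, Shamai and Verdú (2005, 2008), and with Lindeberg interpolation of a smoothed extremum, as in Chatterjee (2005). Localization by a pilot estimate follows Nussbaum (1996).

*The parameter spaces.* For each $n$, take a partition of $\mathcal X$ into cells of measure at least $n^{-1/2}$. Let $\bar f_n$ be the function obtained by averaging $f$ over each cell, and put

$$h_n(f)=\frac{f+\bar f_n}{\sqrt{\bar f_n}},\qquad \delta_n=n^{-1/5}+\sup_{f\in\mathcal F}\|f-\bar f_n\|_\infty.\tag{1.4}$$

Thus $h_n(f)$ is the first-order expansion of $2\sqrt f$ around $\bar f_n$.

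The next two theorems follow from the finite sample comparison in Theorem 3 and its consequence, Theorem 4. They are proved in the Appendix.

THEOREM 1. *Suppose that $\varepsilon_0\le f\le1/\varepsilon_0$ for all $f\in\mathcal F$, where $\varepsilon_0>0$. If*

$$\delta_n\log k_n\to0,\tag{1.5}$$

*then $\mathcal G_n(h_n)$ is risk equivalent of order $k_n$ to density estimation and to the Poisson process.*

*In particular, this conclusion holds, for suitable partitions and some $k_n\to\infty$, whenever $\mathcal F$ is totally bounded in $L^\infty(\mu)$ and bounded away from zero.*

No rate is imposed on the entropy of $\mathcal F$, and $\mathcal X$ needs no geometry. For Besov balls the exact boundary can be found. Let $\mu$ be Lebesgue measure on $[0,1]^d$, and fix $M>0$ and $0<\varepsilon_0<1$. For $\alpha>0$ and $1\le p,q\le\infty$, let $\mathcal F(\alpha,p,q)$ consist of the densities with $f\ge\varepsilon_0$ and $\|f-1\|_{\alpha,p,q}\le M$. The Besov norm is recalled in Section A.1.

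THEOREM 2. *Let $\mathcal F=\mathcal F(\alpha,p,q)$.*

(i) *Some sequence of Gaussian shifts is risk equivalent to density estimation if and only if $\alpha>d/p$.*

(ii) *The sequence $\mathcal G_n(2\sqrt f)$ is risk equivalent to density estimation if and only if $\alpha>\max(d/p,d/4)$.*

*In the affirmative cases the order can be $k_n=\lfloor\exp(n^c)\rfloor$ for some $c>0$. In the negative cases equivalence already fails for tests.*

Hence every Hölder ball, in every dimension, has a Gaussian counterpart. The classical model is such a counterpart exactly when $\alpha>d/4$.

In the affirmative cases the losses $\int|\hat f-f|^r$, $1\le r<\infty$, are also covered. Truncate an estimator, average it over cubes of side about $n^{-A'}$, and round it to multiples of $n^{-A'}$. For large $A'$ this increases the loss by $O(n^{-A})$, and after scaling it gives a problem of type (S) with $\log k=O(\log n)$. No general claim is made here for supremum norm loss.

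**2. The comparison relation.** This section collects rules for working with (1.2). All experiments below are dominated. Let $r(\xi,\pi)$ be the Bayes risk of a given problem under a prior $\pi$.

LEMMA 1. *Fix a problem of order $k$. Every $T'$ in $\xi'$ can be matched by some $T$ in $\xi$ as in (1.2) if and only if*

$$r(\xi,\pi)\le K\,r(\xi',\pi)+\eta\tag{2.1}$$

*for every finitely supported prior $\pi$.*

PROOF. Necessity follows by integration. For sufficiency, regard a procedure as a measurable map into the simplex of randomized actions in case (S), or into the ball in case (Q). In the latter case randomization does not help, by Jensen's inequality.

These maps form a convex, weakly compact subset of the $L^2$ space of a dominating probability measure. On this set each risk is convex and norm continuous, hence weakly lower semicontinuous. For a finite parameter set $\mathcal F_0$, the minimax theorem and (2.1) give

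$$\min_T\max_{f\in\mathcal F_0}\{R(f,T)-KR(f,T')\}\le\sup_\pi\{r(\xi,\pi)-Kr(\xi',\pi)\}\le\eta.$$

Compactness yields one $T$ that works for all $f$. □

LEMMA 2. *The relation $\succeq_k$ has the following properties.*

(i) *It is transitive. Constants $(K,\eta)$ and $(K',\eta')$ combine to $(KK',\eta+K\eta')$.*

(ii) *If a randomization of $\xi$ is uniformly within $\eta$ of $\xi'$ in total variation, then $\xi\succeq_k\xi'$ with constants $(1,\eta)$.*

(iii) *If $\xi\succeq_k\xi'$, then $\xi_0\otimes\xi\succeq_k\xi_0\otimes\xi'$ with the same constants.*

(iv) *Suppose $\xi\succeq_k\xi'$ with constants $(K,\eta)$ on each of countably many sets $\mathcal F_g\subset\mathcal F$. Suppose also that a statistic $\hat g$ in $\xi_0$ satisfies $P_f\{f\notin\mathcal F_{\hat g}\}\le\eta_0$ for all $f$. Then $\xi_0\otimes\xi\succeq_k\xi'$ on $\mathcal F$ with constants $(K,\eta+\eta_0)$.*

PROOF. Parts (i) and (ii) are immediate. For (iii), apply (2.1) to the posterior given $\xi_0$, take expectations, and use Lemma 1. For (iv), let $T_g$ match $T'$ on $\mathcal F_g$, and use $T_{\hat g}$. □

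We also use some exact identities. By sufficiency, $\mathcal P_{s+t}$ is equivalent to $\mathcal P_s\otimes\mathcal P_t$, and $\mathcal G_{s+t}(h)$ to $\mathcal G_s(h)\otimes\mathcal G_t(h)$. Adding a known vector to a drift, or applying a linear isometry to it, gives an equivalent experiment. Finally, for a bounded linear operator $\Lambda$,

$$\mathcal G_s(\Lambda h)\ \text{ is a randomization of }\ \mathcal G_t(h)\qquad\text{if }s\|\Lambda\|^2\le t.\tag{2.2}$$

Indeed, one adds to $Z(\Lambda^*\varphi)$ an independent centered Gaussian process with covariance operator $s^{-1}\mathrm{Id}-t^{-1}\Lambda\Lambda^*$.

**3. Main theorem.** Let $\nu$ be a finite measure on a standard Borel space. Let $\lambda_\theta$, $\theta\in\Theta$, be any family of bounded nonnegative measurable functions. Write $\mathcal P(\lambda;\nu)$ for the Poisson experiment with intensity measure $\lambda_\theta\nu$, and $\mathcal G_t(\lambda;\nu)$ for (1.1) with drift $\lambda_\theta$ in $L^2(\nu)$.

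THEOREM 3. *Suppose that $0<\lambda_-\le\lambda_\theta\le\lambda_+<\infty$ for all $\theta$.*

(i) *For every problem of type* (Q) *and every finitely supported prior $\pi$,*

$$r(\mathcal G_{1/\lambda_-}(\lambda;\nu),\pi)\le r(\mathcal P(\lambda;\nu),\pi)\le r(\mathcal G_{1/\lambda_+}(\lambda;\nu),\pi).\tag{3.1}$$

*Thus the corresponding comparisons (1.2) hold with $K=1$ and $\eta=0$.*

(ii) *Let $k\ge2$, $\beta>0$ and $\kappa=(\lambda_+/\lambda_-)^{2\beta+3}$. Then*

$$\mathcal G_{\kappa/\lambda_-}(\lambda;\nu)\ \succeq_k\ \mathcal P(\lambda;\nu)\ \succeq_k\ \mathcal G_{1/(\kappa\lambda_+)}(\lambda;\nu),\tag{3.2}$$

*each with constants $(k^{1/\beta},0)$.*

REMARK 1. The bounds do not depend on $\nu$, $\Theta$ or the dimension. They apply even when the Poisson counts are too sparse for any normal approximation. For densities between two positive constants, with no other assumption, they show that every quadratic problem has the same sample complexity in the Poisson model as in white noise with drift $f$, up to constant factors. Taking $k=2$ and $\beta=1$ gives the same for every test, with error probabilities changed by at most a factor of two.

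PROOF OF THEOREM 3. By Lemma 1 it is enough to compare Bayes risks when $\Theta$ is finite and all $\pi_\theta>0$. Approximate the $\lambda_\theta$ uniformly by functions with values in $[\lambda_-,\lambda_+]$ that are constant on the cells of a common finite partition. The Poisson and Gaussian laws converge in total variation, so the Bayes risks converge. By sufficiency we may therefore assume that $\nu$ consists of finitely many atoms $x$, with masses $\nu_x$.

*Interpolation.* Let $N_x$ be Poisson processes with rates $\nu_x$, and let $B_x$ be standard Brownian motions, all independent. Define

$$Y_\theta(s,t)=\prod_x\lambda_\theta(x)^{N_x(s)}\exp\Big\{-s\nu_x(\lambda_\theta(x)-1)+\sqrt{\nu_x}\,\lambda_\theta(x)B_x(t)-\tfrac12t\nu_x\lambda_\theta(x)^2\Big\}.$$

This is the likelihood vector of $\mathcal P(\lambda;s\nu)\otimes\mathcal G_t(\lambda;\nu)$ under a reference law. The Bayes risk of that experiment is $EU_0(Y(s,t))$, where

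$$U_0(z)=\inf_a\sum_\theta\pi_\theta z_\theta L(\theta,a).$$

Let $U$ be smooth on $(0,\infty)^\Theta$ and homogeneous of degree one. Assume that $U$, $z_\theta\partial_\theta U$ and $z_\theta z_{\theta'}\partial_\theta\partial_{\theta'}U$ are $O(\sum_\theta z_\theta)$. Both choices of $U$ below have these properties. With products of vectors taken coordinatewise, put

$$J(z,y)=\nabla U(z)\cdot(zy)-U(zy),\qquad Q(z,y)=-\tfrac12\nabla^2U(z)[zy,zy].$$

Let $V(s,t)=EU(Y(s,t))$. Itô's formula and Euler's identity $\nabla U(z)\cdot z=U(z)$ give

$$\partial_sV=-\sum_x\nu_x\,EJ(Y(s,t),\lambda(x)),\qquad \partial_tV=-\sum_x\nu_x\,EQ(Y(s,t),\lambda(x)).$$

The supremum of $Y$ over bounded time sets has all moments, so the martingale terms have mean zero and both derivatives are continuous. Suppose that

$$c_-Q(z,y)\le J(z,y)\le c_+Q(z,y)\qquad\text{for all }z\text{ and all }y\in[\lambda_-,\lambda_+]^\Theta.\tag{3.3}$$

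Then $V(s,c_-(1-s))$ is nonincreasing on $[0,1]$, and $V(s,c_+(1-s))$ is nondecreasing. Hence

$$V(0,c_+)\le V(1,0)\le V(0,c_-).\tag{3.4}$$

*Quadratic loss.* Take

$$U(z)=U_0(z)=\sum_\theta\pi_\theta z_\theta\|\psi(\theta)\|^2-\frac{\|\sum_\theta\pi_\theta z_\theta\psi(\theta)\|^2}{\sum_\theta\pi_\theta z_\theta}.$$

Fix $z$, put $W=\sum\pi_\theta z_\theta$, and let $E_z$ denote averaging with weights $\pi_\theta z_\theta/W$. Translating $\psi$ does not change the displayed function, so assume $E_z\psi=0$. Then

$$U(z+szy)=W\Big\{E_z[(1+sy)\|\psi\|^2]-\frac{s^2\|E_z[y\psi]\|^2}{1+sE_zy}\Big\},$$

$$U(zy)=W\Big\{E_z[y\|\psi\|^2]-\frac{\|E_z[y\psi]\|^2}{E_zy}\Big\}.$$

It follows that $Q=W\|E_z[y\psi]\|^2$ and $J=Q/E_zy$. So (3.3) holds with $c_-=1/\lambda_+$ and $c_+=1/\lambda_-$, and (3.4) is (3.1). Since $\kappa\ge1$, this also proves (3.2) for type (Q).

*Finitely many actions.* The Bayes risk of a problem of type (S) is the sum of the Bayes risks of its components. It suffices to treat one component. We may assume that its losses are positive, by adding a constant that later tends to zero. Put

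$$\ell_j(z)=\sum_\theta\pi_\theta z_\theta L(\theta,j),\qquad U(z)=\Big(\sum_{j=1}^k\ell_j(z)^{-\beta}\Big)^{-1/\beta}.$$

As $U_0=\min_j\ell_j$,

$$k^{-1/\beta}U_0\le U\le U_0.\tag{3.5}$$

Fix $z$ and $y$. The weights $w_j=(U(z)/\ell_j(z))^\beta$ sum to one. The ratios $\rho_j=\ell_j(zy)/\ell_j(z)$ lie in $[\lambda_-,\lambda_+]$, and so does $\bar\rho=\sum w_j\rho_j$. Let $\Phi(x)=(\sum w_jx_j^{-\beta})^{-1/\beta}$. Differentiation gives

$$-\nabla^2\Phi(x)[v,v]=\frac{\beta+1}2\,\Phi(x)^{2\beta+1}\sum_{i,j}\frac{w_iw_j}{(x_ix_j)^\beta}\Big(\frac{v_i}{x_i}-\frac{v_j}{x_j}\Big)^2.\tag{3.6}$$

Since $U(z+szy)=U(z)\Phi(\mathbf 1+s\rho)$ and $U(zy)=U(z)\Phi(\rho)$,

$$Q=U(z)\,\frac{\beta+1}4\sum_{i,j}w_iw_j(\rho_i-\rho_j)^2,\qquad J=U(z)\{\bar\rho-\Phi(\rho)\}.$$

Put $x_j(s)=\bar\rho+s(\rho_j-\bar\rho)$ and $g(s)=\Phi(x(s))$. Then $g(0)=\bar\rho$ and $g'(0)=0$, so

$$J=-U(z)\int_0^1(1-s)g''(s)\,ds.$$

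By (3.6),

$$-g''(s)=\frac{\beta+1}2\sum_{i,j}w_iw_j(\rho_i-\rho_j)^2\,\frac{\bar\rho^{\,2}g(s)^{2\beta+1}}{(x_i(s)x_j(s))^{\beta+2}}.$$

All of $\bar\rho$, $g(s)$ and $x_j(s)$ belong to $[\lambda_-,\lambda_+]$. The last fraction therefore lies between $c_-=1/(\kappa\lambda_+)$ and $c_+=\kappa/\lambda_-$. This proves (3.3). Now (3.4), (3.5) and Lemma 1 give (3.2). □

In the following corollary and in Section 4, the sample space, the measure $\nu$, the set $\Theta$ and the functions $u_\theta$ may all depend on $n$. The conclusions are thus uniform in these objects. In both places $\delta_n$ is any positive sequence satisfying (1.5).

COROLLARY 1. *If $\sup_\theta\|u_\theta\|_\infty=O(\delta_n)$, then for fixed $t'>t>0$,*

$$\mathcal P(1+u;t'\nu)\gtrsim\mathcal G_t(u;\nu)\qquad\text{and}\qquad\mathcal G_{t'}(u;\nu)\gtrsim\mathcal P(1+u;t\nu).$$

PROOF. Apply (3.2) to the measures $t'\nu$ and $t\nu$, with $\lambda_\pm=1\pm C\delta_n$ and $\beta=(\log k_n/\delta_n)^{1/2}$. Both $\kappa$ and $k_n^{1/\beta}$ tend to one. □

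**4. Nonlinear changes of the drift.** Corollary 1 gives a drift that is linear in $f$, with a noise level that depends on the center of localization. A global Gaussian shift requires a nonlinear drift. For rough densities the nonlinear terms are far larger than $n^{-1/2}$, so they cannot be discarded. This section shows that a small fraction of the data supplies them.

Fix constants $C,\tau>0$, an integer $j_0$, and real numbers $b_j,c_j$ for $1\le j\le j_0$. Suppose that the sample space is divided into at most $n$ cells $I$, each with $\nu(I)\ge n^\tau$. Let $\nu_I$ be $\nu$ conditioned on $I$. Let $S$ be an operator of the form

$$(Su)(x)=\int S(x,y)u(y)\,\nu_I(dy),\quad x\in I,\qquad |S(x,y)|\le C.\tag{4.1}$$

THEOREM 4. *Suppose that $\sup_\theta\|u_\theta\|_\infty=O(\delta_n)$. Let $v_\theta=u_\theta+w_\theta+e_\theta$, where*

$$w_\theta=\sum_{j=1}^{j_0}\big\{b_j(Su_\theta)^{j+1}+c_j(Su_\theta)^ju_\theta\big\},\qquad\sup_\theta\|e_\theta\|_{L^2(\nu)}=O(n^{-\tau}).$$

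*Then $\mathcal G_{t'}(u;\nu)\gtrsim\mathcal G_t(v;\nu)$ for fixed $t'>t>0$.*

PROOF. The main step is to show that, for any fixed $\varepsilon>0$ and $N>0$,

$$\mathcal G_{4\varepsilon}(u;\nu)\gtrsim\mathcal G_N(w;\nu).\tag{4.2}$$

We pass to a Poisson process, group its points into tuples, and return to white noise on the space of tuples.

A superscript $\pm$ on a measure denotes its product with the uniform law of a sign $\sigma\in\{-1,1\}$. The map $u\mapsto\sigma u(x)$ is an isometry from $L^2(\nu)$ into $L^2(\nu^\pm)$. By Corollary 1,

$$\mathcal G_{4\varepsilon}(u;\nu)\gtrsim\mathcal P(1+\sigma u;2\varepsilon\nu^\pm).$$

In the latter experiment, the number $N_I$ of points in $I\times\{-1,1\}$ is Poisson with mean $2\varepsilon\nu(I)$. Given $N_I$, these points in random order are independent, with density $1+\sigma u_\theta(x)$ with respect to $\nu_I^\pm$.

Fix an integer $m\ge j_0+3$. Draw independent Poisson variables $M_I$ with means $\varepsilon\nu(I)/m$. By the Poisson tail bounds, $mM_I\le N_I$ for all $I$, except with probability at most $2n\exp(-cn^\tau)$ for some $c>0$. On this event, arrange the first $mM_I$ points of each cell into $M_I$ tuples of length $m$. Up to the stated error in total variation, the tuples form the experiment $\mathcal P(\lambda^*;\nu^*)$, where

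$$\lambda^*_\theta=\prod_{i=1}^m(1+\sigma_iu_\theta(x_i)),\qquad\nu^*=\sum_I\frac{\varepsilon\nu(I)}m(\nu_I^\pm)^{\otimes m}.$$

Since $\lambda_\theta^*=1+O(\delta_n)$, Lemma 2 and a second use of Corollary 1 give

$$\mathcal G_{4\varepsilon}(u;\nu)\gtrsim\mathcal G_{1/2}(\lambda^*;\nu^*).\tag{4.3}$$

We now recover $w_\theta$ from $\lambda_\theta^*$ by a linear operator of small norm. Let $F\in L^2(\nu^*)$, fix a cell $I$, and let $E_I$ be expectation under $(\nu_I^\pm)^{\otimes m}$. For $A=\{i_1<\dots<i_j\}\subset\{1,\dots,m\}$, put

$$F_A(y_1,\dots,y_j)=E_I\Big[F\prod_{i\in A}\sigma_i\ \Big|\ x_{i_1}=y_1,\dots,x_{i_j}=y_j\Big].$$

The functions $F_A(x_{i_1},\dots,x_{i_j})\prod_{i\in A}\sigma_i$ are projections of $F$ onto mutually orthogonal subspaces. Let $F^{(j)}$ be the average of $F_A$ over the sets of size $j$. The inequalities of Jensen and Bessel give

$$\|F^{(j)}\|^2_{L^2(\nu_I^{\otimes j})}\le\binom mj^{-1}E_IF^2\le\binom m2^{-1}E_IF^2,\qquad2\le j\le j_0+1.\tag{4.4}$$

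For $x\in I$ define

$$\begin{aligned}(\Lambda F)(x)=\sum_{j=1}^{j_0}\Big\{&b_j\int F^{(j+1)}(y_0,\dots,y_j)\prod_{i=0}^jS(x,y_i)\,\nu_I(dy_i)\\&+c_j\int F^{(j+1)}(x,y_1,\dots,y_j)\prod_{i=1}^jS(x,y_i)\,\nu_I(dy_i)\Big\}.\end{aligned}$$

If $F=\lambda_\theta^*$, then $F^{(j)}(y_1,\dots,y_j)=\prod_iu_\theta(y_i)$. Thus $\Lambda\lambda_\theta^*=w_\theta$. By (4.1), (4.4) and the Cauchy–Schwarz inequality,

$$\|\Lambda F\|^2_{L^2(\nu)}\le C_1\binom m2^{-1}\sum_I\nu(I)E_IF^2=\frac{2C_1}{\varepsilon(m-1)}\|F\|^2_{L^2(\nu^*)},$$

where $C_1$ does not depend on $m$ or $n$. Choose $m$ so that $N\|\Lambda\|^2\le1/2$. Then (2.2) and (4.3) prove (4.2).

Now choose $\varepsilon$ with $t'-4\varepsilon>t$, and define $N$ by $(t'-4\varepsilon)^{-1}+N^{-1}=t^{-1}$. By splitting and Lemma 2(iii),

$$\mathcal G_{t'}(u;\nu)\gtrsim\mathcal G_{t'-4\varepsilon}(u;\nu)\otimes\mathcal G_N(w;\nu).$$

The sum of the two observations on the right is an observation of $\mathcal G_t(u+w;\nu)$.

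It remains to restore $e_\theta$. Under the drift $u_\theta+w_\theta$, the log likelihood ratio against the drift $v_\theta$ is $N(\zeta^2/2,\zeta^2)$, with $\zeta^2=t\|e_\theta\|^2=O(n^{-2\tau})$. For fixed $K>1$, the ratio therefore exceeds $K$ with probability $O(\exp(-cn^{2\tau}))$. So the risk of any procedure under the first drift is at most $K$ times its risk under the second, plus this probability. Hence $\mathcal G_t(u+w;\nu)\gtrsim\mathcal G_t(v;\nu)$. □

**5. Sharpness.** This section shows that Theorem 1 fails with $\varepsilon=0$ in (1.3), even for tests. It also shows that (1.5) cannot be weakened to boundedness of $\delta_n\log k_n$. The partitions in (1.4) are taken to be the finest dyadic grids whose cells have measure at least $n^{-1/2}$.

THEOREM 5. (i) *If $\alpha<d/4$, there are finite sets $\mathcal F_n\subset\mathcal F(\alpha,\infty,\infty)$ with the following property. For testing $f=1$ against $f\in\mathcal F_n$, the minimax sum of error probabilities tends to $0$ in $\mathcal G_n(h_n)$ and to $1$ in $\mathcal D_n$.*

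(ii) *There is a class of densities between $1/2$ and $3/2$, totally bounded in $L^\infty[0,1]$, such that $\delta_n\log n=O(1)$ and the relation $\mathcal G_n(h_n)\gtrsim\mathcal P_{tn}$ fails with $k_n=n$ for every $0<t<1$.*

We first set up a family that is also used for Theorem 2. Let $b_1,b_2,b_3$ be translates of a nonzero, nonnegative $C^\infty$ function, with disjoint compact supports in $(0,1)^d$. Put $\phi_j=3b_j-b_1-b_2-b_3$. Then $\int\phi_j=0$ and $\sum_j\phi_j=0$. The numbers $a_2=\int\phi_j^2$ and $a_3=\int\phi_j^3$ are positive and do not depend on $j$. For $m=\ell^d$ and $\sigma\in\{1,2,3\}^m$, set

$$f_\sigma(x)=1+\delta\sum_{i\in\{0,\dots,\ell-1\}^d}\phi_{\sigma_i}(\ell x-i).\tag{5.1}$$

By (A.2), $f_\sigma\in\mathcal F(\alpha,p,q)$ if $\delta\le c\ell^{-\alpha}$ for a small constant $c$.

Let $L_\sigma$ be the likelihood ratio of $f_\sigma$ against $1$ in $\mathcal D_n$ or in $\mathcal P_n$, and let $E_0$ be expectation under $f=1$. For independent uniform $\sigma,\sigma'$, the inner product $\langle f_\sigma-1,f_{\sigma'}-1\rangle$ is a sum of $m$ independent centered terms of size $O(\delta^2/m)$. The usual second moment calculation [Ingster and Suslina (2003)] and Hoeffding's lemma give

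$$E_0(E_\sigma L_\sigma)^2\le E\exp\{n\langle f_\sigma-1,f_{\sigma'}-1\rangle\}\le\exp(Cn^2\delta^4/m).\tag{5.2}$$

PROOF OF THEOREM 5. (i) Take $\delta=n^{-1/4+\gamma}$, and let $\ell$ be a power of two with $m\asymp n^{1+5\gamma}$. For small $\gamma>0$ and large $n$, all $f_\sigma$ belong to the class. The bound (5.2) tends to one. Each $f_\sigma$ has cell averages equal to one, so $h_n(f_\sigma)-h_n(1)=f_\sigma-1$.

Put $\Gamma=a_2n\delta^2/2$ and $\Delta=a_3n\delta^3/24$. Under $f_\sigma$, the log likelihood ratio has mean $\Gamma$ in $\mathcal G_n(h_n)$. In $\mathcal D_n$ its mean is

$$n\int f_\sigma\log f_\sigma=\Gamma-4\Delta+o(\Delta).$$

Both variances are $O(n\delta^2)=o(\Delta^2)$. Draw $N=\lceil e^{\Gamma-2\Delta}\rceil$ independent uniform vectors $\sigma^1,\dots,\sigma^N$, and let $\mathcal F_n$ consist of the corresponding densities.

In white noise, reject if one of the $N$ log likelihood ratios exceeds $\Gamma-\Delta$. The level is at most $Ne^{-\Gamma+\Delta}\to0$. The power tends to one uniformly, by Chebyshev's inequality.

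For $\mathcal D_n$ we use a soft covering argument [cf. Han and Verdú (1993)]. Let $L'_\sigma=L_\sigma\mathbb 1\{\log L_\sigma\le\Gamma-3\Delta\}$. Chebyshev's inequality gives $E_0(L_\sigma-L'_\sigma)\to0$ uniformly in $\sigma$. Averaging also over the draw,

$$EE_0\Big(\frac1N\sum_jL'_{\sigma^j}-E_\sigma L'_\sigma\Big)^2\le\frac{e^{\Gamma-3\Delta}}N\le e^{-\Delta}.$$

Together with (5.2), this gives $EE_0|N^{-1}\sum_jL_{\sigma^j}-1|\to0$. For some sequence of draws, a mixture over $\mathcal F_n$ is therefore asymptotically indistinguishable from $f=1$.

(ii) Let $\chi_{j,i}$ equal $1$ on the left half and $-1$ on the right half of the $i$th dyadic interval of length $2^{-j}$, and $0$ elsewhere. Take the class of all

$$1+j^{-1}\sum_{i=1}^{2^j}\sigma_i\chi_{j,i},\qquad j\ge2,\quad\sigma_i\in\{-1,1\}.$$

It is totally bounded, and $\delta_n=O(1/\log n)$.

Fix a small $x>0$. Choose $j$ so that $\lambda=n2^{-j}$ lies in $[x^3\log n,2x^3\log n)$. Then $2^j\le n$ for large $n$, and $j^{-1}\log n\to\log2$. Give the signs at level $j$ the uniform prior. The action is an index $i$, and the loss is $\mathbb 1\{\sigma_i=-1\}$.

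Let $\ell=\lceil x\log n\rceil$. In $\mathcal P_{tn}$, a given interval has $\ell$ points in its left half and none in its right half with probability at least

$$e^{-\lambda}\Big(\frac{t\lambda}{4\ell}\Big)^\ell\ge n^{-2x^3-2x\log(8/(tx^2))}\ge n^{-1/2},$$

provided $x$ is small. The intervals are independent, so such an interval exists with probability tending to one. Its posterior odds in favor of $\sigma_i=1$ are $((j+1)/(j-1))^\ell\to4^x$. The Bayes risk is thus at most $(1+4^x)^{-1}+o(1)$.

In $\mathcal G_n(h_n)$ the drift is $f+1$. The sufficient statistics are independent $Y_i\sim N(a\sigma_i,1)$, where $a=\sqrt\lambda/j$. The Bayes risk is

$$\tfrac12-\tfrac12E\max_i\tanh(aY_i)\ge\tfrac12-\tfrac12\big(a^2+a\sqrt{2\log(2n)}\big)\ge\tfrac12-x^{3/2}-o(1).$$

For small $x$ we have $\frac12-x^{3/2}>(1+4^x)^{-1}$, which rules out the stated relation. □

## APPENDIX

**A.1. Besov balls.** Let $\omega_s(f,t)_p$ be the $L^p$ modulus of smoothness of order $s=\lfloor\alpha\rfloor+1$ on $[0,1]^d$. The norm of $B(\alpha,p,q)$ is

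$$\|f\|_{\alpha,p,q}=\|f\|_p+\big\|t^{-\alpha}\omega_s(f,t)_p\big\|_{L^q((0,1),dt/t)}.$$

We use two standard facts for $\alpha>d/p$ [see DeVore and Popov (1988)]. First, a Besov ball is bounded in a Hölder space of some positive exponent. Second, let $S$ be the $L^2$ projection onto piecewise polynomials of a sufficiently large fixed degree, on the dyadic cubes of side $1/\ell$. Then

$$\|f-Sf\|_4\le C\|f\|_{\alpha,p,q}\,\ell^{-\alpha+d(1/p-1/4)_+}.\tag{A.1}$$

Suppose next that $\ell\ge1$, that a smooth function $u$ is supported on a set of measure $V$, and that its derivatives of each order $0\le j\le s$ are $O(\delta\ell^j)$. Then $\omega_s(u,t)_p\le C\delta V^{1/p}\min\{1,(t\ell)^s\}$. For every $\alpha>0$ this gives

$$\|u\|_{\alpha,p,q}\le C\delta\ell^\alpha V^{1/p}.\tag{A.2}$$

**A.2. Proof of Theorem 1.** Let $g$ range over the functions that are constant on the cells, with rational values in $[\varepsilon_0/2,2/\varepsilon_0]$. Put

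$$\mathcal F_g=\{f\in\mathcal F:\|\bar f_n-g\|_\infty\le n^{-1/5}\}.$$

For fixed $\varepsilon>0$, each of $\mathcal P_{\varepsilon n}$ and $\mathcal G_{\varepsilon n}(h_n)$ has a statistic $\hat g$ such that

$$\sup_fP_f\{f\notin\mathcal F_{\hat g}\}=O(n^{-A})\qquad\text{for every }A.\tag{A.3}$$

In the Poisson model, truncate and round the histogram. In white noise, the cell averages of the observation have means $2\sqrt{\bar f_n}$ and variances at most $\varepsilon^{-1}n^{-1/2}$. Halve and square them, then truncate and round. In both cases the Poisson or normal tail bound gives a failure probability of at most $2n^{1/2}\exp(-cn^{1/10})$.

Fix $g$, and for $f\in\mathcal F_g$ set

$$\nu=ng\mu,\qquad u=f/g-1,\qquad v=h_n(f)/\sqrt g-2.$$

Then $\mathcal P_{tn}=\mathcal P(1+u;t\nu)$, and $\mathcal G_{tn}(h_n)$ is equivalent to $\mathcal G_t(v;\nu)$. Both $u$ and $v$ are uniformly $O(\delta_n)$. Averaging over cells, denoted by a bar, has the form (4.1), and $\nu(I)\ge\varepsilon_0n^{1/2}/2$. Direct calculation gives

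$$v=u+\{(1+\bar u)^{-1/2}-1\}u+\{(2+\bar u)(1+\bar u)^{-1/2}-2\}.\tag{A.4}$$

Since $1+\bar v/2=\sqrt{1+\bar u}$, the inverse relation is

$$u=v+\tfrac12\bar vv-\tfrac14\bar v^2.\tag{A.5}$$

The two braces in (A.4) vanish at $\bar u=0$ to first and second order, respectively. Replace them by their Taylor polynomials of degrees two and three. As $\|\bar u\|_\infty=O(n^{-1/5})$, the remainder has $L^2(\nu)$ norm $O(n^{-1/10})$. So Theorem 4 applies to (A.4). It also applies to (A.5), with $u$ and $v$ interchanged. Together with Corollary 1, this shows that for all fixed $t'>t>0$,

$$\mathcal P_{t'n}\gtrsim\mathcal G_{tn}(h_n)\qquad\text{and}\qquad\mathcal G_{t'n}(h_n)\gtrsim\mathcal P_{tn}\tag{A.6}$$

on $\mathcal F_g$, uniformly in $g$.

Split off a part of size $\varepsilon n$, with $\varepsilon<t'-t$, from the experiment on the left, and use it to compute $\hat g$. By (A.3) and Lemma 2(iv), (A.6) holds on all of $\mathcal F$. This is the asserted equivalence.

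Finally, suppose that $\mathcal F$ is totally bounded. Given $\eta>0$, choose a finite $\eta$-net. Choose a finite partition into cells of positive measure on which each member of the net has essential oscillation at most $\eta$. Then every $f\in\mathcal F$ is within $3\eta$ of its cell averages, and the partition is admissible for all large $n$. Letting $\eta$ decrease slowly gives $\delta_n\to0$. Hence (1.5) holds for some $k_n\to\infty$. □

**A.3. Proof of Theorem 2.**

*Sufficiency in* (i). If $\alpha>d/p$, the class is uniformly Hölder continuous. With the dyadic partitions of Section 5, $\delta_n=O(n^{-2c})$ for some $c>0$. Theorem 1 applies with $k_n=\lfloor\exp(n^c)\rfloor$.

*Sufficiency in* (ii). If $\alpha>\max(d/p,d/4)$, then $4\alpha-4d(1/p-1/4)_+>d$. By (A.1), we can choose a small $\gamma>0$ and a dyadic grid with $\ell^d\asymp n^{1-\gamma}$ such that

$$n\sup_f\|f-Sf\|_4^4=O(n^{-\gamma}).\tag{A.7}$$

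Choose $0<\tau<\gamma/2$ so that the oscillation of $f$ on each cube is uniformly $o(n^{-\tau})$. Let $g$ range over the functions that are constant on the cubes, with rational values in a sufficiently wide compact subinterval of $(0,\infty)$. Put $\mathcal F_g=\{f\in\mathcal F:\|f-g\|_\infty\le n^{-\tau}\}$. The pilot estimates of Section A.2, computed on this grid, satisfy (A.3) in $\mathcal P_{\varepsilon n}$ and in $\mathcal G_{\varepsilon n}(2\sqrt f)$. Their failure probabilities are at most $2n\exp(-cn^{\gamma-2\tau})$.

On $\mathcal F_g$ set $\nu=ng\mu$, $u=f/g-1$ and $v=\phi(u)$, where $\phi(x)=2\sqrt{1+x}-2$. Then $\mathcal G_{tn}(2\sqrt f)$ is equivalent to $\mathcal G_t(v;\nu)$. The projection $S$ has the form (4.1), and $u-Su=(f-Sf)/g$. Each of $u$, $v$ and $Su$ is uniformly $O(n^{-\tau})$. Taylor's formula gives

$$v=u+\{\phi(Su)-\phi'(Su)Su\}+\{\phi'(Su)-1\}u+O((u-Su)^2).$$

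The braces vanish at $Su=0$ to second and first order, respectively. Replace them by Taylor polynomials of large fixed degree. By (A.7), the total remainder is $O(n^{-\tau})$ in $L^2(\nu)$. So Theorem 4, with $\delta_n=n^{-\tau}$, passes from $u$ to $v$.

For the other direction, evaluate the Taylor polynomial of $\phi$ of degree $j$ at $Su$. The result is a piecewise polynomial of fixed degree, and it differs from $v$ by $O(|u-Su|+n^{-\tau(j+1)})$. Let $S'$ be the projection onto piecewise polynomials of that degree. It has the form (4.1), so it is bounded on $L^4$. For large $j$ it follows that $n\|v-S'v\|_4^4=O(n^{-\gamma})$. Now

$$u=v+\tfrac14v^2=v+\tfrac12(S'v)v-\tfrac14(S'v)^2+\tfrac14(v-S'v)^2,$$

so Theorem 4 also passes from $v$ to $u$. Corollary 1 and Lemma 2(iv) complete the argument as in Section A.2, with $k_n=\lfloor\exp(n^{\tau/2})\rfloor$.

*Necessity in* (i). Suppose $\alpha\le d/p$. With $\phi_1$ as in Section 5, (A.2) shows that $f_n(x)=1+c\phi_1(n^{1/d}x)$ belongs to $\mathcal F$ for small fixed $c>0$. On the pair $\{1,f_n\}$, the experiment $\mathcal P_{tn}$ is equivalent to the Poisson experiment $\Pi_t$ with intensities $t$ and $t(1+c\phi_1)$ on the unit cube. This experiment does not depend on $n$, and its laws are continuous in $t$ in total variation.

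Any Gaussian shift restricted to the pair is equivalent to $\{N(0,1),N(a_n,1)\}$ with $a_n\ge0$. Along a subsequence, $a_n\to a\in[0,\infty]$. Suppose (1.3) holds for tests. Letting $n\to\infty$ and then $\varepsilon\to0$ shows that $\Pi_1$ and the limiting Gaussian pair have the same Bayes testing risks for every prior. These risks determine the null distribution of the likelihood ratio.

In $\Pi_1$ that ratio is not constant, and it equals one when no point is observed. It therefore equals one with probability strictly between zero and one. For the Gaussian pair, this probability is one if $a=0$ and zero otherwise. This is a contradiction.

*Necessity in* (ii). By (i), only the case $\alpha\le d/4$ remains. Fix a large $N$. In (5.1), take $\ell=\lceil(Nn)^{1/d}\rceil$ and $\delta=cm^{-1/4}\le c\ell^{-\alpha}$. Consider testing $f=1$ against the uniform mixture of the $f_\sigma$. By (5.2), every test in $\mathcal P_{2n}$ has a sum of error probabilities of at least $1-C/N$.

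On the other hand, $\int2\sqrt{f_\sigma}\le2-c'\delta^2$ for all $\sigma$. In $\mathcal G_n(2\sqrt f)$ the statistic $Z(1)$ has variance $1/n$. For large $n$ it therefore gives a test whose sum of error probabilities is at most $1-c''/\sqrt N$. The constants do not depend on $N$. Taking $N$ large shows that $\mathcal P_{2n}\gtrsim\mathcal G_n(2\sqrt f)$ fails for tests, and so does (1.3). □

## REFERENCES

Brown, L. D., Carter, A. V., Low, M. G. and Zhang, C.-H. (2004). Equivalence theory for density estimation, Poisson processes and Gaussian white noise with drift. *Ann. Statist.* **32** 2074–2097.

Brown, L. D. and Zhang, C.-H. (1998). Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. *Ann. Statist.* **26** 279–287.

Chatterjee, S. (2005). A simple invariance theorem. arXiv:math/0508213.

DeVore, R. A. and Popov, V. A. (1988). Interpolation of Besov spaces. *Trans. Amer. Math. Soc.* **305** 397–414.

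Efromovich, S. and Samarov, A. (1996). Asymptotic equivalence of nonparametric regression and white noise model has its limits. *Statist. Probab. Lett.* **28** 143–145.

Guo, D., Shamai, S. and Verdú, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inform. Theory* **51** 1261–1282.

Guo, D., Shamai, S. and Verdú, S. (2008). Mutual information and conditional mean estimation in Poisson channels. *IEEE Trans. Inform. Theory* **54** 1837–1849.

Han, T. S. and Verdú, S. (1993). Approximation theory of output statistics. *IEEE Trans. Inform. Theory* **39** 752–772.

Ingster, Yu. I. and Suslina, I. A. (2003). *Nonparametric Goodness-of-Fit Testing Under Gaussian Models.* Springer, New York.

Körner, J. and Marton, K. (1977). Comparison of two noisy channels. In *Topics in Information Theory* 411–423. North-Holland, Amsterdam.

Le Cam, L. (1964). Sufficiency and approximate sufficiency. *Ann. Math. Statist.* **35** 1419–1455.

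Le Cam, L. (1985). Sur l'approximation de familles de mesures par des familles gaussiennes. *Ann. Inst. H. Poincaré Probab. Statist.* **21** 225–287.

Low, M. G. and Zhou, H. H. (2007). A complement to Le Cam's theorem. *Ann. Statist.* **35** 1146–1165.

Makur, A. and Polyanskiy, Y. (2018). Comparison of channels: Criteria for domination by a symmetric channel. *IEEE Trans. Inform. Theory* **64** 5704–5725.

Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. *Ann. Statist.* **24** 2399–2430.

Ray, K. and Schmidt-Hieber, J. (2018). The Le Cam distance between density estimation, Poisson processes and Gaussian white noise. *Math. Stat. Learn.* **1** 101–170.

Ray, K. and Schmidt-Hieber, J. (2019). Asymptotic nonequivalence of density estimation and Gaussian white noise for small densities. *Ann. Inst. H. Poincaré Probab. Statist.* **55** 2195–2208.

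Shende, N. V. and Wagner, A. B. (2017). The stochastic-calculus approach to multi-receiver Poisson channels. arXiv:1708.04258.

Teh, A. and Polyanskiy, Y. (2023). Comparing Poisson and Gaussian channels (extended). arXiv:2306.16735.

Torgersen, E. (1991). *Comparison of Statistical Experiments.* Cambridge Univ. Press.
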